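\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\nl}{\smallskip\noindent}
\newcommand{\giu}{\medskip\noindent}
\newcommand{\Giu}{\bigskip\noindent}
\newcommand{\qed}{\hfill$\square$}

\title{On the optimality of the order $\e$ for the non--torus set\\ of generic analytic nearly--integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

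\begin{abstract}
\noindent
Let
\begin{equation}\label{H}
H(y,x)=h(y)+\e f(x)
\end{equation}
be a real--analytic Hamiltonian with $n\ge3$ degrees of freedom and $h$ non--degenerate, for instance $h=\frac12|y|^2$, and let $a=1/(2n-4)$. For an open and dense set of potentials $f$ and all small $\e$, there is a set of Liouville measure at least $c\e$ which meets no invariant Lagrangian torus of distortion smaller than $\exp(c\e^{-a})$. On this set tangent vectors grow exponentially up to times of order $\e^{-1/2-a}$. Apart from the restriction on the distortion, this is the lower bound conjectured by Arnold, Kozlov and Neishtadt.
\end{abstract}

\section{Introduction and results}

Classical KAM theory fills the phase space of a nearly--integrable system with invariant tori up to a set of measure $O(\sqrt\e)$. Most of what is left consists of secondary tori, which are created by the perturbation at simple resonances. Arnold, Kozlov and Neishtadt conjectured that, for generic systems with $n\ge 3$, the set of points lying on no torus at all has measure of order $\e$ \cite[Remark 6.18]{AKN}.

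\nl
The conjecture consists of two inequalities. For generic mechanical systems the upper bound, up to a power of $|\ln\e|$, was announced by Biasco and Chierchia in \cite{BC1} and proved in \cite{BC2}; see \cite{BBCZ} for convex $h$ and \cite{MNT} for an earlier local result. The lower bound rests, in \cite{AKN} and \cite{BC1}, on a heuristic argument. Near a double resonance, averaging and rescaling give a Hamiltonian $\frac12Ap\cdot p+V(q)$ on $\R^2\times\T^2$ with no small parameter, and such a Hamiltonian is expected to have a set of positive measure free of tori.

\nl
To use this argument for generic $f$ one needs chaos of positive measure {\sl which survives all small perturbations}, since the averaged system is only an approximation. The classical examples of positive metric entropy \cite{DL,BT} are not known to have this property. We construct an example which has it, and we place it at one of the infinitely many double resonances of \eqref{H}.

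\nl
{\sl The outcome is the conjectured lower bound for generic analytic potentials, with one exception: tori whose distortion is exponentially large in a power of $1/\e$ are not excluded.}

\Giu
{\bf Functional setting and distortion}

\nl
Let $n\ge3$, let $B\subset\R^n$ be open, let $h$ be real--analytic on $B$, and put $\omega=\nabla h$. We assume:

\nl
(H) {\sl At some point of $B$ one has $\omega\ne0$, and the Hessian $h''$ is non--degenerate both on $\R^n$ and on $\omega^\perp$.}

\nl
This holds whenever $h''$ is positive definite. As in \cite{BC1}, for $s>0$ let $\cB^n_s$ be the space of real functions on $\T^n=\R^n/2\pi\Z^n$ with zero average and
$$|f|_s=\sup_k|f_k|e^{|k|s}<\infty ,\qquad |k|=\textstyle\sum|k_j| .$$
Let $\mu_s$ be the probability on its unit ball for which the numbers $f_ke^{|k|s}$, one for each pair $\pm k$, are independent and uniform in the unit disk. Let $\cB^n_{s,0}$ be the closure in $\cB^n_s$ of the trigonometric polynomials.

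\nl
Denote by $\Phi^t$ the flow of $H$. The {\sl distortion} of an invariant Lagrangian $C^1$ torus $\cT\subset B\times\T^n$ is
$$
\Delta(\cT)=\sup_{t\in\R,\ z\in\cT}\big\|D\Phi^t(z)|_{T_z\cT}\big\| .
$$
If an embedding $\varphi:\T^n\to\cT$ conjugates a linear flow, Diophantine or not, to $\Phi^t$, then $\Delta(\cT)\le\sup\|D\varphi\|\,\sup\|(D\varphi)^{-1}\|$. Thus every KAM torus, primary or secondary, has finite distortion.

\Giu
{\bf The class $\cU$ of ``chaotic'' potentials}

\nl
We call a smooth Hamiltonian $\cH(p,q)$ on $\R^2\times\T^2$ {\sl stably chaotic} if there are $L\ge2$, $c>0$, an integer $r$ and a $C^r$ neighborhood of $\cH$ on $\{|p|\le L\}$ with the following property. For each smooth Hamiltonian in this neighborhood, with flow $\phi^\tau$, the points whose forward orbit stays in $\{|p|\le L-1\}$ and satisfies
$$\|D\phi^\tau\|\ge c\,e^{c\tau}\qquad\forall\,\tau\ge0$$
form a set of measure at least $c$.

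\nl
A {\sl double resonance} is a pair $(\Lambda,y^0)$, where $\Lambda=\Z k_1+\Z k_2$ is the intersection of $\Z^n$ with a plane, $y^0\in B$, the vector $\omega(y^0)$ is non--zero and orthogonal to $\Lambda$, and the matrices $h''(y^0)$ and $A=(h''(y^0)k_i\cdot k_j)_{i,j=1,2}$ are invertible. Put
$$f_\Lambda(q)=\sum_{j\in\Z^2}f_{j_1k_1+j_2k_2}\,e^{{\rm i}j\cdot q}.$$
{\sl Let $\cU$ be the set of $f\in\cB^n_s$ such that $\frac12Ap\cdot p+f_\Lambda(q)$ is stably chaotic for at least one double resonance.}

\Giu
{\bf Theorem}\\
{\sl Assume {\rm (H)} and let $a=1/(2n-4)$.

\nl
{\bf (a)} For every $f\in\cU$ there are $c,\e_0>0$ such that, for all $0<\e<\e_0$, there is a set $\cN_\e\subset B\times\T^n$ of measure at least $c\e$ on which
\begin{equation}\label{growth}
\|D\Phi^t\|\ge c\sqrt\e\;e^{c\sqrt\e\,t}\qquad\text{for }\ 0\le t\le c\,\e^{-1/2-a}.
\end{equation}
The set $\cN_\e$ meets no invariant Lagrangian torus with $\Delta(\cT)\le\exp(c\e^{-a})$.

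\nl
{\bf (b)} The set $\cU$ is open in $\cB^n_s$, it contains an open and dense subset of $\cB^n_{s,0}$, and it has positive $\mu_s$--measure.

\nl
{\bf (c)} Suppose that all harmonics of $f\in\cU$ lie in the lattice $\Lambda$ of the definition; there are trigonometric polynomials of this kind. Then \eqref{growth} holds for all $t\ge0$, and $\cN_\e$ meets no invariant Lagrangian torus of finite distortion.}

\Giu
{\bf Comments and remarks}

\begin{itemize}
\item[(i)] Part (a) falls short of the full conjecture. It shows that the lower bound can fail for $f\in\cU$ only if a set of measure of order $\e$ is filled with tori of distortion larger than $\exp(c\e^{-a})$, which is $e^{c/\sqrt\e}$ for $n=3$. We do not rule this out. Beyond the time in \eqref{growth} the remainder of the averaging can no longer be ignored, and our argument needs an exactly two--dimensional return map.

\item[(ii)] Let $h=\frac12|y|^2$ and let $B$ be the unit ball. The upper bound $C\e|\ln\e|^{11n+4}$ of \cite{BC2} holds for $\mu_s$--almost every $f$, so it holds together with (a) on a set of potentials of positive probability. For $f\in\cU$, no construction which produces tori of distortion polynomial in $1/\e$ can leave out only a set of measure $o(\e)$.

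\item[(iii)] It is asked in \cite{BC1} for which $h$ the bound $\e|\ln\e|^{\rm const}$ holds. Strict convexity of the function $h$ does not give it for all potentials. Let $h=\sum y_j^m$ with $m\ge4$ even, and $0\in B$. Lemma 1 below, with $p^0=(1,1)$, gives a trigonometric polynomial $V$ such that $p_1^m+p_2^m+V(q)$ is stably chaotic. Take $f=V(x_1,x_2)$ and rescale $(y_1,y_2)=\e^{1/m}p$. Then a Lyapunov exponent is positive on a set of measure at least $c\e^{2/m}$, and by \eqref{tori} this set meets no KAM torus.

\item[(iv)] The analytic core is the Proposition of Section 2. Its proof adapts the strategy by which OpenAI \cite{O} proved that the standard map has positive entropy at large parameters, in the quantitative form due to Slijep\v cevi\'c \cite{S}. We take from these works the mean shortfall of growth, the scarcity of cancellations through a third--order relation, the near independence of the two ends of an expanding orbit segment, and the quadratic inequality which closes the argument. Their theorems concern one family of maps of the torus, while we need an open set of maps of a disk, so we give a complete proof. Their balance across scales is replaced by the direct count of Lemma 4.
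\end{itemize}

\section{Proof of the Theorem}

We first state the result on planar maps, whose proof is given in Section 3. In this statement, in Steps 1 and 2 below, and in Section 3, $z=(x,y)$ is a point of the plane and $\log$ is the logarithm in base 2.

\nl
Let $Q=[0,1]^2$ and $R_\iota=[\frac\iota2,\frac{\iota+1}2]\times[0,1]$ for $\iota=0,1$. Let $G^d$ be the set of points of $Q$ at distance at least $d$ from $\partial R_0\cup\partial R_1$. The two branches of a slightly sheared baker's map are
$$
B_\iota(x,y)=\Big(2x-\iota,\ \frac{y+\iota}2+\sigma\iota\,(2x-\iota)\Big).
$$

\nl
{\bf Proposition.} {\sl For every $C_0\ge1$ there is an integer $w\ge1$ such that the following holds for all small $\d>0$. Put
$$K=\lceil C_0\log(1/\d)\rceil,\qquad W=wK,\qquad\sigma=2^{-3W}.$$
Let $F$ preserve area and orientation, and assume:

\nl
{\rm (F1)} $F$ and $F^{-1}$ are defined on $[-1,2]^2$, with $C^4$ norms at most $2^K$;

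\nl
{\rm (F2)} $F(\Omega)=\Omega$ for a compact set with $Q\subset\Omega\subset[-\frac12,\frac32]^2$ and area at most $1+C_0\d$;

\nl
{\rm (F3)} $\|F-B_\iota\|_{C^2}\le2^{-K^2}$ on $G^{\d/2}\cap R_\iota$, for $\iota=0,1$.

\nl
Then the set of $z\in\Omega$ with $\|DF^i(z)\|\ge2^{i/2}$ for all $i\ge0$ has area at least $\frac12$.}

\giu
{\sl Step 1. An open set of maps satisfying {\rm (F1)--(F3)}}

\nl
Let $m=\lceil1/\d\rceil$ and $N(x,y)=(x^{2m}+y^{2m})^{1/2m}$. Then $N$ lies between the maximum norm and $1+\d/2$ times that norm. Let $\psi\in\R/2\pi\Z$ be proportional to the area swept by the ray through $(x,y)$ inside $\{N\le1\}$. The area form is a constant times $N\,dN\wedge d\psi$, so the map
$$T_\chi:(N,\psi)\mapsto(N,\psi+\chi(N))$$
preserves area. By symmetry it is a rigid quarter turn where $\chi=\pm\pi/2$. We use functions $\chi$ which equal $\pm\pi/2$ on $[0,\frac12]$ and vary on the scale $\d$. Then $T_\chi^{\pm1}$ are smooth, with $C^4$ norms at most $\d^{-C}$.

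\nl
Identify $[-1,1]^2$ affinely with $R_0$, $R_1$ or $Q$. Define $F_0$ by applying the following three maps in order.
\begin{itemize}
\item A diffeomorphism supported in the interior of $R_1$ and equal to $(x,y+2\sigma(2x-1))$ on $G^{\d/2}\cap R_1$. It is the time--one map of a cut--off quadratic Hamiltonian.
\item In each $R_\iota$, a map $T_\chi$ which is the identity for $N\ge1-\d/8$ and a quarter turn for $N\le1-\d/4$. In the coordinates $\xi=2x-\iota$ and $y$, this turn is $(\xi,y)\mapsto(y,1-\xi)$.
\item A map $T_\chi$ attached to $Q$ which equals $(x,y)\mapsto(1-y,x)$ for $N\le1+\d$, has $\chi'\neq0$ on $[1+2\d,1+3\d]$, and is the identity for $N\ge1+4\d$.
\end{itemize}
Then $F_0=B_\iota$ on $G^{\d/2}\cap R_\iota$, and (F1) holds with room to spare for an absolute constant $C_0$. On the annulus $1+2\d\le N\le1+3\d$ around $Q$, $F_0$ is an integrable twist map. By Moser's twist theorem \cite{M}, every area--preserving map which is $C^r$--close to $F_0$, for a suitable $r$, has an invariant curve going around this annulus. The curve bounds a disk $\Omega$ as in (F2).

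\nl
We now fix $\d$. {\sl All area--preserving maps sufficiently $C^r$--close to $F_0$ on a large disk satisfy the hypotheses of the Proposition.}

\giu
{\sl Step 2. From maps to potentials}

\nl
{\bf Lemma 1.} {\sl Let $U$ be a smooth function on $\R^2$. Suppose that, at some point $p^0$, $\nabla U$ is a non--zero multiple of a non--zero integer vector and the level curve of $U$ has non--zero curvature. Then $U(p)+V(q)$ is stably chaotic for some trigonometric polynomial $V$.}

\nl
{\bf Proof.} We first approximate $F_0$, in $C^r$ on compact sets, by a composition of H\'enon--like maps
$$T_g(x,y)=(y,-x+g(y)),\qquad g\text{ a polynomial}.$$
This is due to Turaev \cite{T}, and the argument is short. The map $T_0$ has order four, and $T_g\circ T_0^{-1}$ is the shear $(x,y+g(x))$. Hence these compositions form a group, which contains $SL_2(\R)$ and the flows of all Hamiltonians $(\alpha x+\beta y)^k$. Such Hamiltonians span the polynomials. Every smooth area--preserving diffeomorphism of the plane is the time--one map of a time--dependent Hamiltonian. The Weierstrass theorem and the Lie--Trotter formula now give the approximation. Let $T_{g_{m-1}}\circ\dots\circ T_{g_0}$ be so close to $F_0$ that it lies in the open set of Step 1.

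\nl
After a unimodular change of coordinates, $\nabla U(p^0)=(c_1,0)$ with $c_1>0$. The level curve through $p^0$ is then $p_1=p_1^0-\frac b2(p_2-p^0_2)^2+\dots$ with $b\ne0$. Take
$$V(q)=\varrho^2Z(q_1,q_2/\varrho),$$
where $\varrho$ is small and $Z(t,\xi)$ is smooth, $2\pi$--periodic in $t$ and compactly supported in $\xi$. On the energy level $U(p^0)$ use $t=q_1$ as time, and put $q_2=\varrho\xi$ and $p_2=p_2^0+\varrho\zeta$. As $\varrho\to0$ the equations of motion converge, with all derivatives on compact sets, to
$$
\dot\xi=b\zeta,\qquad\dot\zeta=-\partial_\xi Z(t,\xi)/c_1 .
$$
Put $t_0=2\pi/m$. Let $Z$ be a sum of short smooth pulses in $t$, of integral one, starting at the times $jt_0$ and multiplied by functions $Z_j(\xi)$, for $0\le j<m$. As the pulses shrink, the map from time $jt_0$ to time $(j+1)t_0$ converges in $C^r$. In the coordinates $(x,y)=(\xi-bt_0\zeta,\xi)$ its limit is
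$$(x,y)\mapsto\big(y,\ 2y-x-bt_0Z_j'(y)/c_1\big).$$
We choose $Z_j$ so that this is $T_{g_j}$ on a large compact set.

\nl
For short pulses and small $\varrho$, the return map to $\{q_1=0\}$ therefore lies in the open set of Step 1. This remains true for all energies in a small interval and for all Hamiltonians $C^{r+1}$--close to $U+V$ on a ball $\{|p|\le L\}$. In particular, we may replace $V$ by a trigonometric polynomial.

\nl
Apply the Proposition on each of these energy levels. Return times are bounded above and below, and the flow is uniformly transverse to the section. So $\|DF^i\|\ge2^{i/2}$ for all $i$ gives $\|D\phi^\tau\|\ge ce^{c\tau}$ for all $\tau\ge0$, for initial points in a short flow box over the section. In the flow box, Liouville measure is the product of area, energy and time. Fubini's theorem gives the lemma. \qed

\giu
{\sl Step 3. Proof of part {\bf (b)}}

\nl
Being stably chaotic is an open condition in some $C^r$, and $f\mapsto f_\Lambda$ is continuous from $\cB^n_s$ to $C^r$. Hence $\cU$ is open.

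\nl
Near the point in (H) the map $\omega$ is a local diffeomorphism. Choose there a point $y^1$ at which $\omega$ has rationally independent components. Choose a plane $P\subset\omega(y^1)^\perp$ on which $h''(y^1)$ is non--degenerate. Take rational planes $P_j\to P$, and points $y^j\to y^1$ with $\omega(y^j)\perp P_j$. For large $j$ the pair $(P_j\cap\Z^n,y^j)$ is a double resonance. Since $P$ contains no non--zero integer vector, the shortest non--zero vector of $P_j\cap\Z^n$ has length tending to infinity.

\nl
Given a trigonometric polynomial $f$, we can therefore choose a double resonance with $f_\Lambda=0$. Lemma 1 applies to $U=\frac12Ap\cdot p$ at $p^0=A^{-1}k$, for any $k\in\Z^2$ with $A^{-1}k\cdot k\ne0$. It gives a potential $V$, which we may take with zero average. By the rescaling $p\mapsto\sqrt\la\,p$, the Hamiltonian $U+\la V$ is stably chaotic for every $\la>0$. Thus
$$f(x)+\la V(k_1\cdot x,k_2\cdot x)\in\cU\qquad\forall\,\la>0 .$$
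This proves density in $\cB^n_{s,0}$.

\nl
Taking $f=0$ and $\la$ small, we obtain a potential as in part (c), inside the open unit ball. Any potential in the unit ball whose coefficients up to a sufficiently high order are close to those of this one is $C^r$--close to it, and so belongs to $\cU$. This event has positive $\mu_s$--measure.

\giu
{\sl Step 4. Averaging at the double resonance}

\nl
Let $f\in\cU$. After a unimodular change of variables, $\Lambda=\Z^2\times\{0\}$. Write $y=(\check y,\hat y)$, $x=(q,\hat x)$ and $k=(\check k,\hat k)$, with $\check y\in\R^2$. The potential is analytic and bounded in some strip $|{\rm Im}\,x|<2s'$.

\nl
Since $A$ is invertible, the surface $\partial_{\check y}h=0$ is, near $y^0$, a graph $y_*(\hat y)$ over a small ball $\hat B\subset\R^{n-2}$. Since $h''$ is invertible, $\hat\omega(\hat y)=\partial_{\hat y}h(y_*(\hat y))$ is a diffeomorphism on $\hat B$, and we may assume that it is bounded away from zero. There is $\gamma>0$ such that, for every $M\ge1$, the set
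$$
\mathcal D_M=\{\hat y\in\hat B:\ |\hat k\cdot\hat\omega(\hat y)|\ge\gamma M^{3-n}\ \text{ for all }\ 0<|\hat k|\le M\}
$$
has at least half the measure of $\hat B$. For $n=3$ this is clear. For $n\ge4$ the excluded measure is at most $C\gamma M^{3-n}\sum_{0<|\hat k|\le M}|\hat k|^{-1}\le C\gamma$.

\nl
We use P\"oschel's Normal Form Lemma \cite{P} in the following form, where the constants depend only on $n$ and on bounds for $h''$ and $f$. {\sl Suppose that $|k\cdot\omega(y_0)|\ge\alpha$ for all $k\notin\Lambda$ with $|k|\le M$, and that
$$\rho\le c_0\alpha/M,\qquad\e\le c_0\alpha\rho/M,\qquad Ms'\ge6 .$$
Then there is a real--analytic symplectic embedding $\Psi$ of $\{|y-y_0|<\rho/2,\ |{\rm Im}\,x|<s'/6\}$ into $\{|y-y_0|<\rho,\ |{\rm Im}\,x|<s'\}$ such that
$$
H\circ\Psi=h+g+f_*,\qquad|g-\e f_{\Lambda,M}|\le C\frac{\e^2M}{\alpha\rho},\qquad|f_*|\le C\e e^{-Ms'/6}.
$$
Here $g$ has only harmonics in $\Lambda$, and $f_{\Lambda,M}$ is the truncation of $f_\Lambda$ at order $M$.}

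\nl
Let $L$ be the constant in the definition of stable chaos, and let $\kappa>0$ be a small constant. Take
$$
M=\big\lfloor(\kappa/\sqrt\e)^{1/(n-2)}\big\rfloor,\qquad\alpha=\gamma M^{3-n},\qquad\rho=4L\sqrt\e,\qquad y_0\in y_*(\mathcal D_M).
$$
Both $\rho M/\alpha$ and $\e M/(\alpha\rho)$ are $O(\kappa)$, so the lemma applies. Put $y=y_0+\sqrt\e\,(p,\hat p)$ and $\tau=\sqrt\e\,t$, and divide the Hamiltonian by $\e$.

\nl
If $f_*$ is dropped, $\hat p$ is conserved. Up to an additive constant, $(p,q)$ is then governed by
$$
\tfrac12Ap\cdot p+f_\Lambda(q)+O\big({\rm diam}\,\hat B+|\hat p|+\kappa+\sqrt\e+e^{-cM}\big).
$$
By Cauchy's estimates the error is measured in $C^r$ on $\{|p|\le L\}$. Take $\hat B$ and $\kappa$ small, and restrict $\hat p$ to a small fixed ball. The definition of stable chaos then gives a set of measure at least $c$ in the variables $(p,\hat p,x)$, on which the truncated flow stays in $\{|p|\le L-1\}$ and has derivative of norm at least $ce^{c\tau}$ for all $\tau\ge0$.

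\nl
The rescaled vector field has first and second derivatives bounded independently of $\e$, because its only large term is a constant. By Gronwall's inequality, restoring $f_*$ changes the flow and its derivative by at most $Ce^{C\tau-cM}$. So the lower bound persists, with a smaller constant, for $0\le\tau\le cM$. In the rescaled variables $D\Psi$ and its inverse are bounded, by Cauchy's estimates and symplecticity. Undoing the rescaling costs a factor $\sqrt\e$. We obtain \eqref{growth} on a set of measure at least $c\e^{n/2}$, contained in $\{|y-y_0|<\rho\}$.

\nl
The set $\mathcal D_M$ contains at least $c\e^{-(n-2)/2}$ points for which these balls are disjoint. The union $\cN_\e$ of the corresponding sets has measure at least $c\e$. Its orbits stay in a fixed compact subset of $B\times\T^n$ during the time in \eqref{growth}.

\nl
Under the hypothesis of (c), the same argument works with $\Psi={\rm id}$ and $f_*=0$, and gives \eqref{growth} for all $t\ge0$.

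\giu
{\sl Step 5. Excluding the tori}

\nl
Let $\cT$ be an invariant Lagrangian torus through a point of $\cN_\e$. With respect to the splitting $T\cT\oplus(T\cT)^\perp$, the derivative of the flow is block triangular. Because $\cT$ is Lagrangian, the second diagonal block is the inverse transpose of the first. So both have norm at most $\Delta(\cT)$, over any time interval.

\nl
Write $D\Phi^t$ as a product of $\lceil t\rceil$ factors of bounded norm. Its off--diagonal block is a sum of $\lceil t\rceil$ terms, each at most $C\Delta(\cT)^2$. Hence
\begin{equation}\label{tori}
\|D\Phi^t\|\le C(1+t)\,\Delta(\cT)^2 .
\end{equation}
Comparing this with \eqref{growth} at $t=c\e^{-1/2-a}$ gives $\Delta(\cT)>\exp(c'\e^{-a})$ for small $\e$. In case (c) we let $t\to\infty$ and get $\Delta(\cT)=\infty$. This proves parts {\bf (a)} and {\bf (c)}. \qed

\section{Proof of the Proposition}

The constants $C,c$ depend only on $C_0$, except in Step 5, and $o(1)$ refers to $\d\to0$. We choose the parameters in the following order. First $w$ is so large that every factor $2^{CK}$ below is at most $2^{W/100}$. Then $\theta\le1/(28w)$ is small, and $\eta=\theta^2$. Finally $\d$ is small.

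\nl
Let $\Pb$ be normalized area on $\Omega$, and write $z_i=F^iz$ and $G=G^\d$. The step from $i$ to $i+1$ is {\sl good} if $z_i\in G$, and {\sl bad} otherwise. A given step is bad with probability $O(\d)$. During $O(W)$ consecutive steps in $G^{\d/2}$, replacing $F$ by the maps $B_\iota$ produces errors below $2^{-K^2/2}$. We call such errors negligible and usually omit them.

\nl
Give the point $z$ the weight $m(z)=1+\d$ if $z\in G$, and $m(z)=2K$ otherwise. Put
$$
S(s,t)=\sum_{s\le i<t}m(z_i),\qquad S_i=S(0,i),\qquad D(s,t)=S(s,t)-\log\|DF^{t-s}(z_s)\| .
$$
The {\sl shortfall} $D$ is non--negative and superadditive. We shall show that $\E D(0,N)/N$ is small for all $N$. Each definition and statement below has a backward version, in which $F$ is replaced by $F^{-1}$, the two axes are exchanged, and the weights are $m(z_{-1}),m(z_{-2}),\dots$

\giu
{\sl Step 1. Moving frames}

\nl
Given a unit vector $v$ at $z$, let $v_i=DF^i(z)v$ have length $\la_i$ and angle $\vt_i$. Put
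$$d_i=m(z_i)-\log(\la_{i+1}/\la_i).$$
Then $d_i\ge0$, and $d_i\ge K$ at a bad step. There are functions $\Theta$ and $\Gamma$ such that
\begin{equation}\label{rec}
\vt_{i+1}=\Theta(z_i,\vt_i),\qquad\log\la_{i+1}=\log\la_i+\Gamma(z_i,\vt_i),\qquad\partial_\vt\Theta(z_i,\vt_i)=\la_i^2/\la_{i+1}^2 .
\end{equation}
Let $\perp$ denote rotation by $\pi/2$. Since $\det DF=1$,
\begin{equation}\label{frame}
DF^i(z)(\gamma v+v^\perp)=\Big(\gamma+\sum_{l<i}b_l\Big)v_i+\la_i^{-2}v_i^\perp,\qquad b_l=\la_l^{-2}\beta(z_l,\vt_l).
\end{equation}
Here $\beta=(DFe^\perp\cdot DFe)/|DFe|^2$ with $e=(\cos\vt,\sin\vt)$, so $|\beta|\le\|DF\|^2$. The derivatives of $\Theta,\Gamma,\beta$ up to order three are at most $2^{CK}$.

\nl
Let $\alpha\in\{\eta,\theta\}$, and suppose that
\begin{equation}\label{pliss}
\sum_{j\le l<i}d_l\le\alpha\,S(j,i)\qquad\text{for all }j<i\le r .
\end{equation}
Then $\la_i\ge\la_j2^{(1-\alpha)S(j,i)}$. Moreover, step $i\in[j,r)$ can be bad only if $S(j,i)\ge K/(2\alpha)$. Therefore
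\begin{equation}\label{tail}
\sum_{i\le l<r}|b_l|\le C\la_j^{-2}\,2^{-(2-6\alpha)S(j,i)}\qquad(j\le i\le r).
\end{equation}

\nl
For $v=e_1$ put $\phi_r(z)=-\sum_{l<r}b_l$. We say that $z$ is {\sl $r$--regular} if \eqref{pliss} holds with $v=e_1$, $j=0$ and $\alpha=\eta$. Equivalently, $\la_i\ge2^{(1-\eta)S_i}$ for all $i\le r$. In that case the vector $u=\phi_re_1+e_2$ satisfies
\begin{equation}\label{contr}
|DF^iu|\le C2^{-(1-6\eta)S_i}\quad(i\le r),\qquad|DF^ru|=1/\la_r,\qquad|\phi_r|\le C\sigma .
\end{equation}
The last bound holds because $\vt_l$ and $\beta$ are $O(\sigma)$ up to the first bad step, and \eqref{tail} controls the remaining terms.

\giu
{\sl Step 2. Long cancellations are rare}

\nl
Let $\cR_\ell$ be the set of $z\in\Omega$ for which there are a unit vector $u$ and integers $p,q>0$ with
$$
S(0,q),\ S(-p,0)\in[\ell,\ell+2K],\qquad|DF^q(z)u|,\ |DF^{-p}(z)u|\le2^{-(1-10\eta)\ell}.
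$$

\nl
{\bf Lemma 2.} {\sl If $\ell\ge K/\eta$, then $\Pb(\cR_\ell)\le C2^{-c\ell}$.}

\nl
The reason is that the contracted direction of the maps $B_\iota$ is constant, while that of their inverses jumps at every scale. A smooth map cannot match the two.

\nl
{\bf Proof.} {\sl (A) Good levels.} Let $z\in\cR_\ell$. Choose $v\in\{e_1,e_2\}$ with $|\det(v,u)|\ge\frac12$, rescale $u$ to the form $\gamma v+v^\perp$, and put $u_i=DF^i(z)u$. Since $\la_q\ge1/|u_q|$, we have
$$
\sum_{i<q}d_i\le13\eta\ell,\qquad\Big|\gamma+\sum_{l<q}b_l\Big|\le2^{-1.9\ell}.
$$
Following \cite{Pl}, call $j\in[0,q]$ a {\sl Pliss time} if $\sum d_l\le\theta\sum m(z_l)$ on every subinterval of $[0,q]$ which begins or ends at $j$. By a greedy covering, each of the two conditions fails for at most $\theta^{-1}\sum d_i\le13\theta\ell$ times. The bad steps have total weight at most $2\sum d_i$. Hence there are at least $(1-C\theta)\ell$ Pliss times.

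\nl
At Pliss times the numbers $\log\la_j$ lie in $[0,\ell+2K]$ and are $(1-\theta)$--separated. Call an integer $k\in[\ell/4,\ell/2]$ a {\sl good level} if $\log\la_j\in[k,k+2)$ for some Pliss time $j$. If $k$ is not good, then $(k,k+1)$ misses all the non--overlapping intervals $[\log\la_j-1+\theta,\log\la_j]$. So all but $C\theta\ell$ levels are good.

\nl
Let $j$ be a Pliss time at a good level. Then $\ell/4\le S_j\le0.6\,\ell$. Since $K/(2\theta)\ge14W$, the $7W$ steps before $j$ and the $7W$ steps after $j$ lie in $[0,q]$ and are good. The growth of $v_i$ during the steps before $j$ forces $v_j$ to be within $2^{-W}$ of the horizontal. By \eqref{frame} and \eqref{tail}, and because $|u_i|\ge1/\la_i$,
\begin{equation}\label{window}
|u_{i+6W}|\le2^{3K-6W}|u_i|\qquad\text{for }|i-j|\le2 .
\end{equation}
All of this also holds backward, with the same $v$ and $\gamma$.

\nl
{\sl (B) Smoothness at a Pliss time.} Let $j$ be a Pliss time at level $k$. Consider the segment $z+\tau v$ with
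$$|\tau|\le\rho_k:=2^{1-k-4W},$$
and regard $z_i,\la_i,\vt_i,b_i$ as functions of $\tau$. Put $T_i=S(i,j)$, computed at $\tau=0$. At $\tau=0$ we have
$$2^{k-T_i}\le\la_i\le2^{k+2-(1-\theta)T_i}.$$
We work on the largest interval around $\tau=0$ on which all $\la_i$, $i\le j$, stay within a factor 2 of their values at $\tau=0$.

\nl
Say that a sequence $X_i(\tau)$, $i\le j$, has {\sl order} $\nu$ if
$$|X_i|\le2^{C(K+\theta T_i)}\,2^{\nu(k-T_i)} .$$
Thus $\la_i^{\pm1}$ has order $\pm1$. Orders add in products and are unchanged by shifting the index by one. If $\nu\ge1$, the partial sums $\sum_{l\le i}X_l$ again have order $\nu$, because $\theta$ is small.

\nl
We claim that, for $\nu=1,2,3$, the $\nu$--th derivatives of $z_i$, $\vt_i$ and $\log\la_i$ have order $\nu$. We argue by induction on $\nu$. For $z_i$ the claim follows from $z_i'=\la_i(\cos\vt_i,\sin\vt_i)$. Differentiating \eqref{rec} gives
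$$
\la_{i+1}^2\vt_{i+1}^{(\nu)}=\la_i^2\vt_i^{(\nu)}+\la_{i+1}^2X_i,
$$
where $X_i$ involves only derivatives already estimated and has order $\nu$. Since $\vt_0$ is constant, summation gives the claim for $\vt_i$. Summing the second equation in \eqref{rec} gives it for $\log\la_i$.

\nl
The case $\nu=1$ shows that $z_i,\vt_i,\log\la_i$ vary by at most $2^{CK+k}\rho_k=o(1)$. So the interval on which we work is the whole segment.

\nl
By \eqref{frame}, the vector $DF^j(\gamma v+v^\perp)$ has a given direction $\chi$ exactly when
\begin{equation}\label{Phi}
\gamma=\Phi(\tau,\chi):=-\sum_{l<j}b_l+\la_j^{-2}\cot(\chi-\vt_j).
\end{equation}
The third derivatives of the $b_l$ have order one. Hence, for $\chi$ nearly perpendicular to $v_j$,
\begin{equation}\label{third}
|\partial_\tau^3\Phi|\le2^{CK+k},\qquad\partial_\chi\Phi=-(1+o(1))\,\la_j(0)^{-2}.
\end{equation}

\nl
{\sl (C) Holes.} Fix $v\in\{e_1,e_2\}$ and a set $\Sigma$ of levels. Let $X$ be the set of points of $\cR_\ell$ for which, for some $u,p,q$, the choice $v$ is allowed in (A) and all levels of $\Sigma$ are good both forward and backward. We claim that there is an absolute constant $\kappa>0$ with the following property.

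\nl
$(*)$ {\sl For $z\in X$ and $k\in\Sigma$, the segment $\{z+\tau v:|\tau|\le\rho_k\}$ contains a subsegment of length $\kappa\rho_k$ disjoint from $X$.}

\nl
Let $j^+$ and $j^-$ be forward and backward Pliss times of $z$ at level $k$, and let $\la=|DF^{-j^-}(z)v|$. Define $\iota_l$ by $z_{-j^--l-1}\in R_{\iota_l}$. Let $Y(\tau)$ be the ordinate of
$$B_{\iota_{4W-1}}^{-1}\circ\dots\circ B_{\iota_0}^{-1}\big(F^{-j^-}(z+\tau v)\big).$$
The curve $F^{-j^-}(z+\tau v)$ is nearly vertical, so $|Y'|=(1+o(1))2^{4W}\la$. Also $Y(0)\in[0,1]$. Hence $J=\{\tau:0.1\le Y(\tau)\le0.9\}$ is a subinterval of $[-\rho_k,\rho_k]$ of length at least $c\rho_k$.

\nl
Let $z'=z+\tau v\in X$ with $\tau\in J$, and let $u=\gamma v+v^\perp$ be its contracted vector. By (B), the numbers $\la_i$ of $z$ and $z'$ agree within a factor $1+o(1)$ up to the times $j^\pm$. They are at most $2^{\ell/2+3}$ there, so $j^+$ and $j^-$ are smaller than the times $q$ and $p$ of $z'$. The Pliss inequalities then show that the Pliss times of $z'$ at level $k$ differ from $j^\pm$ by at most 2. Thus \eqref{window} applies to $z'$ at the times $j^\pm$, and the next $6W$ steps are good.

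\nl
The derivative of $B_\iota$ doubles the first coordinate and sends the slope $t$ to $\sigma\iota+t/4$. So \eqref{window} has two consequences:
\begin{itemize}
\item $u_{j^+}$ is within $2^{4K-12W}$ of the vertical;
\item $u_{-j^-}$ has slope $\sigma\sum_{l<6W}4^{-l}\iota'_l+O(2^{4K-12W})$, where $\iota_l'$ are the branches followed by $z'$.
\end{itemize}

\nl
We check by induction that $\iota'_l=\iota_l$ for $l<4W$. The branch $\iota'_l$ is determined by the side of $\frac12$ on which the ordinate of $z'_{-j^--l}$ lies, and this ordinate is at distance at least $\d/4$ from $\frac12$. Suppose that the earlier branches agree. If $4W-l>2K$, the ordinate is within $2^{1-2K}\ll\d$ of that of $z_{-j^--l}$. If $4W-l\le2K$, it equals
$$\sum_{l\le i<4W}2^{l-i-1}\iota_i+2^{l-4W}Y(\tau)+O(\sigma),$$
where $0.1\le Y\le 0.9$ and $\sigma\ll2^{-2K}$. In both cases $\iota_l'=\iota_l$.

\nl
The next branch $\iota'_{4W}$ is $0$ if $Y(\tau)<\frac12$ and $1$ if $Y(\tau)>\frac12$. Since $\sigma4^{-4W}=2^{-11W}$, the slope of $u_{-j^-}$ is $t_0+2^{-11W}(\psi+o(1))$, where $t_0$ does not depend on $z'$ and
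\begin{equation}\label{jump}
\psi\in[0,\tfrac13]\ \text{ if }\ Y(\tau)<\tfrac12,\qquad\psi\in[1,\tfrac43]\ \text{ if }\ Y(\tau)>\tfrac12 .
\end{equation}
Let $\Phi^+(\tau)$ be the forward function \eqref{Phi} for the vertical direction, and $\Phi^-(\tau)$ the backward one for the slope $t_0$. Put $A=2^{-11W}\la^{-2}$. By \eqref{third},
$$
\gamma=\Phi^+(\tau)+o(A)=\Phi^-(\tau)-A(\psi+o(1)).
$$
Again by \eqref{third}, $\Phi^--\Phi^+$ differs from a quadratic polynomial by at most $2^{CK+k}\rho_k^3=o(A)$. So a single quadratic polynomial in $\tau$ equals $\psi+o(1)$ at all points of $X$ with $\tau\in J$.

\nl
Suppose that $X$ meets every subinterval of $J$ of length $\kappa\rho_k$. Interpolation at three well separated points bounds the polynomial by $C$ on $J$, and its derivative by $C/\rho_k$. But by \eqref{jump} it changes by at least $\frac12$ on an interval of length $3\kappa\rho_k$ around the point where $Y=\frac12$. This is impossible for small $\kappa$, and $(*)$ follows.

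\nl
{\sl (D) Counting.} We use a standard porosity argument (compare \cite{KR}). Fix a line parallel to $v$, and let $X(\rho)$ be the $\rho$--neighborhood, in this line, of its intersection with $X$. For $k\in\Sigma$ take a maximal $4\rho_k$--separated subset of this intersection. The middle halves of the holes given by $(*)$ at its points are disjoint, and lie in $X(2\rho_k)\setminus X(\kappa\rho_k/4)$. Therefore
$$|X(\kappa\rho_k/4)|\le(1-\kappa/24)\,|X(2\rho_k)| .$$
Apply this along levels of $\Sigma$ spaced at least $\log(8/\kappa)$ apart, and use Fubini's theorem. If $\#\Sigma\ge\ell/8$, we get $\Pb(X)\le C2^{-2c\ell}$, with $c$ independent of $\theta$.

\nl
By (A), $\cR_\ell$ is covered by the sets $X$ for which $\Sigma$ omits at most $C\theta\ell$ levels. For small $\theta$ there are at most $2^{c\ell}$ such sets. \qed

\giu
{\sl Step 3. Past and future are nearly independent}

\nl
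Define $\tilde m$ and $\tilde D$ like $m$ and $D$, but with $G^{2\d}$ in place of $G$. Put
$$
U^+(r)=\Pb\big(\tilde D(0,i)\ge\eta i/2\ \text{ for some }1\le i\le r\big),
$$
and define $U^-(r)$ in the same way with $\tilde D(-i,0)$.

\nl
{\bf Lemma 3.} {\sl The probability that $z$ is neither forward $r$--regular nor backward $r'$--regular is at most $C\d W+C\,U^+(r)\,U^-(r')$.}

\nl
{\bf Proof.} We construct a Lipschitz foliation along whose leaves the forward failure persists. The construction is of the type used in \cite{BeC}. Throughout, $v=e_1$.

\nl
{\sl (A) Admissible points.} Call $(z,r)$ {\sl admissible} if $r\ge W$, $z_0,\dots,z_W\in G$, and there is a sequence $T_i$, with $T_0=0$ and increments in $[1,2K]$, such that
\begin{equation}\label{adm}
2^{0.99T_i-1}\le\la_i\le2^{T_i+1}\qquad(i\le r).
\end{equation}
Then \eqref{frame} gives
\begin{equation}\label{admtail}
\sum_{i\le l<r}|b_l|\le2^{-1.9T_i}\quad(W\le i\le r),\qquad|\phi_r|\le2^{-1.8W},\qquad\|DF^i\|\le C\la_i\quad(i\le r).
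\end{equation}
These bounds remain true under the {\sl relaxed conditions} in which $G$ is replaced by $G^{\d/2}$ and $\pm1$ in \eqref{adm} by $\pm2$.

\nl
Let $z(\tau)$ be a $C^1$ curve along which the relaxed conditions hold, and suppose that $|z_i'|\le C2^{\alpha T_i}$ for $i\le r$, with $\alpha=-0.4$ or $\alpha=1$. By \eqref{rec},
$$\la_i^2\vt_i'=\sum_{l<i}\la_{l+1}^2\,\partial_z\Theta(z_l,\vt_l)\,z_l' .$$
The terms with $l<W$ are negligible by (F3). Hence $\vt_i'$ is negligible for $i\le W$, and $|\vt_i'|\le2^{(\alpha+0.05)T_i}$ afterwards. Inserting this in the formulas for $\log\la_i$ and $b_i$ and summing, we get
\begin{equation}\label{der}
\begin{aligned}
&|(\log\la_i)'|\le2^{-W/4}&&\text{if }\alpha=-0.4,\\
&|(\log\la_i)'|\le2^{1.1T_i},\quad|\phi_i'|\le2^{-W/2}&&\text{if }\alpha=1 .
\end{aligned}
\end{equation}

\nl
{\sl (B) A Lipschitz field of slopes.} Put $\epsilon(z,r)=\la_r(z)^{-1.5}$. We claim that, for any two admissible pairs,
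\begin{equation}\label{lip}
|\phi_r(z)-\phi_{\bar r}(\bar z)|\le\tfrac1{100}|z-\bar z|+\epsilon(z,r)+\epsilon(\bar z,\bar r).
\end{equation}
Let $d=|z-\bar z|$. If $d\ge2^{-1.5W}$, this follows from \eqref{admtail}. Otherwise let $T$ be the sequence of $z$, and let $i\le\min(r,\bar r)$ be the largest index with $2^{1.2T_i}d\le1$. Then $i\ge W$, because $T_W\le1.02W$.

\nl
The first $W$ images of the segment from $z$ to $\bar z$ lie in $G^{\d/2}$. By continuity and \eqref{der} with $\alpha=1$, the numbers $\la_l$, $l\le i$, change along it by a factor $1+o(1)$, and $|\phi_i(z)-\phi_i(\bar z)|\le2^{-W/2}d$. By \eqref{admtail}, the differences $\phi_r(z)-\phi_i(z)$ and $\phi_{\bar r}(\bar z)-\phi_i(\bar z)$ are at most $C\la_i(z)^{-1.8}$. If $i=r$ or $i=\bar r$, the $\epsilon$ terms absorb them. If not, then $2^{1.2(T_i+2K)}d>1$, and they are at most $d/1000$. This proves \eqref{lip}.

\nl
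Now define on $\R^2$
$$
\phi(z)=\inf\big\{\phi_{\bar r}(\bar z)+\epsilon(\bar z,\bar r)+\tfrac1{100}|z-\bar z|:\ (\bar z,\bar r)\text{ admissible}\big\},
$$
truncated to $[-\frac1{100},\frac1{100}]$. This function is $\frac1{100}$--Lipschitz. By \eqref{lip}, $|\phi(z)-\phi_r(z)|\le\epsilon(z,r)$ for every admissible pair. We call {\sl leaves} the solutions of $dx/dy=\phi(x,y)$.

\nl
{\sl (C) Failure persists along leaves.} Call $z$ {\sl central} if $z_i\in G^{10\d}$ for $|i|\le W+1$. This fails with probability $O(\d W)$. Let $z$ be central and not $r$--regular, and let $r_0\le r$ be the first index with $\la_{r_0}<2^{(1-\eta)S_{r_0}}$. Then $r_0>W$, and $2^{0.99S_i}\le\la_i\le2^{S_i}$ for all $i\le r_0$.

\nl
Follow the leaf from $z$ until it has covered the range $\frac14\le y\le\frac34$. We show by continuity that all its points $\bar z$ give admissible pairs $(\bar z,r_0)$, with the sequence $T_i=S_i$ of $z$. As long as this is so, the tangent vector differs from $\phi_{r_0}e_1+e_2$ by at most $\epsilon(\bar z,r_0)$, in the direction $e_1$. By \eqref{frame} and \eqref{admtail}, its $i$--th image has length at most $C2^{-0.4S_i}$. By \eqref{der}, the numbers $\la_i$ therefore change only by a factor $1+o(1)$.

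\nl
It remains to check the position of $\bar z_i$ for $i\le W$. Its abscissa moves by at most $C2^{-0.4W}\ll\d$. Its ordinate is $2^{-i}(y+I_i)+O(\sigma)$, for a fixed integer $0\le I_i<2^i$. As $y$ moves from its initial value into and across $[\frac14,\frac34]$, the distance of $2^{-i}(y+I_i)$ from $\{0,1\}$ decreases at most by a factor 4. So $\bar z_i\in G^{2\d}$, and the continuity argument closes.

\nl
For $W<i\le r_0$ we have $|\bar z_i-z_i|<\d$. Hence $\tilde m(\bar z_i)\ge m(z_i)$ for all $i\le r_0$. By \eqref{admtail}, at $\bar z$ we have
$$\tilde D(0,r_0)\ge\eta S_{r_0}-C\ge\eta r_0/2 .$$

\nl
{\sl (D) The product bound.} Let $X$ be the set of central points which fail in both directions. Let $\xi(z)$ be the abscissa at which the leaf through $z$ meets $\{y=\frac12\}$. Let $\zeta(z)$ be the ordinate at which the leaf of the backward construction meets $\{x=\frac12\}$. The functions $\xi-x$ and $\zeta-y$ are $\frac1{10}$--Lipschitz on $Q$. So $(\xi,\zeta)$, $(\xi,y)$ and $(x,\zeta)$ are bi--Lipschitz coordinates, with absolute constants. By (C), $|\xi(X)|\le CU^+(r)$ and $|\zeta(X)|\le CU^-(r')$. Therefore
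$$\Pb(X)\le C\,|\xi(X)|\,|\zeta(X)|\le C\,U^+(r)\,U^-(r').$$
\qed

\giu
{\sl Step 4. The shortfall along one orbit}

\nl
Fix $z\in\Omega$ and $N\ge\d^{-1/2}$. Call a time $t\in[0,N]$ {\sl forward regular} if $z_t$ is $(N-t)$--regular, and {\sl backward regular} if $z_t$ is backward $t$--regular. Let $\cJ$ be the sum of the weights $m(z_t)$ over those $0\le t<N$ for which either the step is bad or the time is regular in neither direction.

\nl
{\bf Lemma 4.} {\sl One has
$$
D(0,N)\le CK\sqrt N+C\d N+\frac C\eta\,\cJ+\sum_{t<N}\ \sum_{\ell\ge K/\eta}9\ell\,{\bf 1}_{\cR_\ell}(z_t).
$$}

\nl
{\bf Proof.} Put $P_{s,t}=DF^{t-s}(z_s)$. For any matrix $P$, a random unit vector $v$ has $|Pv|\le\kappa\|P\|$ with probability at most $\kappa$. So there are unit vectors $v_0$ and $\bar v_N$ such that $v_t=P_{0,t}v_0$ and $\bar v_t=P_{N,t}\bar v_N$ satisfy
$$
|v_t|\ge\frac{\|P_{0,t}\|}{4N},\qquad|\bar v_t|\ge\frac{\|P_{t,N}\|}{4N}\qquad(0\le t\le N),\qquad|\det(v_N,\bar v_N)|\ge\frac{|v_N|}4 .
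$$
Define
$$
I_t=\log\frac{|v_{t+1}|}{|v_t|},\qquad\bar I_t=\log\frac{|\bar v_t|}{|\bar v_{t+1}|},\qquad c_t=\log\frac{|v_t||\bar v_t|}{|\det(v_t,\bar v_t)|}\ge0 .
$$
Then
$$I_t=\bar I_t+c_{t+1}-c_t,\qquad|I_t|,|\bar I_t|\le m(z_t),\qquad D(0,N)\le\sum_{t<N}\big(m(z_t)-I_t\big).$$
The times within $\sqrt N$ of $0$ or $N$ contribute at most $CK\sqrt N$ to the last sum. From now on we consider only the other times. For these,
\begin{equation}\label{ct}
c_t\le\log\frac{16N\|P_{0,t}\|\|P_{t,N}\|}{\|P_{0,N}\|}\le3\min\{S(0,t),S(t,N)\}.
\end{equation}

\nl
Let $t$ be forward regular. Computing a determinant at time $N$ shows that the angle between $\bar v_t$ and the vector $u$ of \eqref{contr} is at most $CN2^{-2(1-\eta)S(t,N)}$. Hence $\bar v_t$ is within $C\sigma$ of the vertical, $\bar I_t\ge m(z_t)-2\d$, and
\begin{equation}\label{vbar}
|\bar v_i|\le C2^{-(1-6\eta)S(t,i)}|\bar v_t|\qquad\text{if }i\ge t\text{ and }S(t,i)\le\tfrac12S(t,N).
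\end{equation}
In the same way, at a backward regular time $v_t$ is within $C\sigma$ of the horizontal and satisfies the backward version of \eqref{vbar}. If in addition the step is good, then $I_t\ge m(z_t)-2\d$.

\nl
Remove the backward regular times. In each remaining interval, also remove the times which precede its first forward regular time, or the whole interval if it has none. Call what is left of each interval a {\sl block}. On a block starting at $t$ we have $\sum I_i\ge\sum\bar I_i-c_t$. We use this on the blocks, and we estimate $I_i$ directly elsewhere. This gives
$$
D(0,N)\le CK\sqrt N+2\d N+2\cJ+\sum_{t\text{ starts a block}}c_t .
$$

\nl
Let $t$ start a block. If no backward regular time precedes it, then $c_t\le CK\sqrt N+3\cJ$ by \eqref{ct}; this happens at most once. Otherwise let $s<t$ be the last backward regular time. All times strictly between $s$ and $t$ are counted in $\cJ$.

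\nl
If all steps in $[s,t)$ are good, then $v_t$ is within $C\sigma$ of the horizontal, and $c_t\le\d$. If not, then $g:=S(s,t)\ge2K$, and $g$ is at most twice the contribution of $[s,t)$ to $\cJ$. So the blocks with $c_t\le9g/\eta$ contribute at most $18\cJ/\eta$.

\nl
In the remaining case put $\ell=\lfloor c_t/8\rfloor$. Then $\ell\ge g/\eta\ge K/\eta$ and $c_t\le9\ell$. It suffices to show that $z_t\in\cR_\ell$. By \eqref{ct}, both $S(t,N)$ and $S(0,s)$ are at least $2(\ell+2K)$. Let $q$ and $p$ be the first integers with $S(t,t+q)\ge\ell$ and $S(t-p,t)\ge\ell$. The angle between $v_t$ and $\bar v_t$ is $O(2^{-8\ell})$, so \eqref{vbar} gives
$$|v_{t+q}|\le C2^{-(1-6\eta)\ell}|v_t| .$$
The backward version of \eqref{vbar} at time $s$, together with $|v_s|\le2^g|v_t|$, gives
$$|v_{t-p}|\le C2^{-(1-6\eta)(\ell-g)+g}|v_t| .$$
Both right--hand sides are at most $2^{-(1-10\eta)\ell}|v_t|$. \qed

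\giu
{\sl Step 5. Conclusion}

\nl
From now on constants may depend on $w$ and $\eta$. Put
$$e_N=\frac{\E D(0,N)}N,\qquad x_N=\frac{2\,\E\tilde D(0,N)}{\eta N}\le C(e_N+\d K).$$
Consider the times $t<N$ such that $\tilde D(t,t+i)\ge\eta i/2$ for some $1\le i\le N-t$. By superadditivity and a greedy covering, there are at most $2\tilde D(0,N)/\eta$ of them. The same holds backward. Taking expectations and using the invariance of $\Pb$, we get $\sum_{r\le N}U^\pm(r)\le Nx_N$. Since $U^\pm$ are non--decreasing,
\begin{equation}\label{U}
U^\pm(r)\le2x_N\quad(r\le N/2),\qquad\sum_{t<N}U^+(N-t)\,U^-(t)\le4Nx_N^2 .
\end{equation}
Lemma 3 now gives $\E\cJ\le CN(\d K+e_N^2)$. By Lemma 2, and because $\eta$ is small, $\sum_{\ell\ge K/\eta}\ell\,\Pb(\cR_\ell)\le\d$. So Lemma 4 yields
\begin{equation}\label{quad}
e_N\le\d^{1/5}+Ce_N^2\qquad\text{for }N\ge\d^{-1/2}.
\end{equation}

\nl
For $N\le2\d^{-1/2}$, a bad step occurs before time $N$ with probability $O(\d^{1/2})$. If none occurs, then $D(0,N)\le2\d N$. Hence $e_N\le\d^{1/5}$ for these $N$.

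\nl
Moreover $|e_{N+1}-e_N|\le CK/N$. So if $N\ge\d^{-1/2}$ and $e_N\le2\d^{1/5}$, then $e_{N+1}\le3\d^{1/5}$, and \eqref{quad} improves this to $e_{N+1}\le2\d^{1/5}$. By induction, $e_N\le2\d^{1/5}$ for all $N$.

\nl
By \eqref{U}, $U^+(r)\le C\d^{1/5}$ for every $r$. Therefore, outside a set of probability at most $C\d^{1/5}$,
$$\log\|DF^i\|\ge i-\tilde D(0,i)\ge i/2\qquad\text{for all }i\ge0 .$$
This proves the Proposition. \qed

\end{document}
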